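\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\ra}{\vartheta}
\newcommand{\ve}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\hf}{\mathring f}
\newcommand{\bW}{\overline W}
\newcommand{\w}{\mathbf w}
\newcommand{\U}{\mathcal U}
\newcommand{\Si}{\mathcal S}
\newcommand{\F}{\mathbb F}
\newcommand{\Po}{\mathcal P}

\begin{document}
\title{Escape Rates and Limiting Distributions for Billiards with Large Holes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the collision map of a finite horizon periodic Lorentz gas with holes of any size. For almost every table, and for all holes in a nested family outside a parameter set of Hausdorff dimension zero, the following alternative holds. Either mass escapes superexponentially, or the surviving mass is asymptotic to $n^d\ra^n$ times a periodic sequence, and the normalized surviving distributions converge along residue classes. The second conclusion holds on every table for every physical hole whose escape rate is below an explicit expansion rate. Exceptional holes do exist: we construct one for which the surviving distribution converges along no arithmetic progression.
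\end{abstract}

Suppose that particles in a dispersing billiard are removed when they reach a hole. How fast does the population decay, and how are the survivors distributed? For sufficiently small holes, Demers, Wright and Young \cite{DWY} proved that a large class of initial distributions share one escape rate and one conditionally invariant limit. This paper treats the same questions with no restriction on the size of the hole.

The small hole theory has since been developed considerably. It now includes a variational principle \cite{DWY2}, H\"older dependence on the hole \cite{DW}, tables with infinite horizon or corners \cite{D1,D2}, and linear response \cite{C}. Much less is known about large holes. Open billiards without eclipse, which have a finite Markov partition, are treated in \cite{LoM}, and large holes that are open only at sparse times in \cite{DL1}. For interval maps there are non-perturbative criteria \cite{LM}. For Anosov maps, \cite{DW} obtains the escape rate for typical holes, including nested families bounded by stable and unstable curves. The survey \cite[Sect.~5.6.1]{DL2} records the lack of satisfactory results for large holes, even for a single billiard map.

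A large hole cannot be treated as a perturbation. Orbits that stay close to its boundary, or close to tangencies, may carry as much of the surviving mass as all the others. We prove that this happens only for exceptional parameters. Averaging over the size of the hole disposes of its boundary, and averaging over the table disposes of the tangencies. Once such orbits are negligible, the surviving mass obeys a renewal equation with finite matrices.

Three of the tools are borrowed. The linear system in Sect.~2 is a form of the classical second variation of length (cf.\ \cite{MM}). The expansion in Sect.~3 adapts the regeneration method for chains with long memory \cite{K,CFF}. The averaging in Sect.~4 is in the spirit of the transversality method \cite{PS}.

Results are stated in Sect.~1. Sect.~2 builds a symbolic model and formulates a gap condition. Sect.~3 derives the asymptotics from this condition. Sect.~4 verifies the condition and constructs the exceptional hole.

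\section{Formulation of Results}

\subsection{Setting of present work}

A \emph{table} is a finite family of convex scatterers $B_i\subset\mathbb R^2$ with $C^3$ boundaries of positive curvature, whose $\mathbb Z^2$-translates are pairwise disjoint. We assume finite horizon: every line meets the interior of some translate. The collision map is $f:M\to M$, and $d\nu=c_\nu\cos\varphi\,dr\,d\varphi$ is its smooth invariant probability. See \cite{CM} for background.

We describe a table by its support functions $h=(h_i)$, which are $C^3$. With $\mathbf n(\al)=(\cos\al,\sin\al)$, the point of $\partial B_i$ with outer normal $\mathbf n(\al)$ is $q_i(\al)=h_i\mathbf n+h_i'\mathbf n'$. The radius of curvature there is $\rho=h_i+h_i''$. Let $\Po_J$ be the space of those $h$ whose components are trigonometric polynomials of degree at most $J$.

A \emph{flight} $z=(i,j,v,\al,\al')$ is the segment from $q_i(\al)$ to $q_j(\al')+v$, where $v\in\mathbb Z^2$ is bounded and $(j,v)\ne(i,0)$. Flights form a finite union $\F$ of $2$-tori. A flight is \emph{free} if it is transversal to the scatterers at both ends and meets no scatterer elsewhere. We identify free flights with their starting points, which form an open subset of $M$ of full measure.

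A \emph{hole} is a set $H=H_t=\{G\le t\}$, where $G:\F\to\mathbb R$ is Lipschitz. Thus any closed set of flights is a hole. For the main example, let $K_1$ be a finite union of closed arcs on the scatterers and $K_2$ a finite union of compact convex sets. Put
\[
G(z)=\min\{\operatorname{dist}(\al,K_1),\ \operatorname{dist}(z,K_2+\mathbb Z^2)\},
\]
where the first distance is measured in the normal angle along the starting scatterer and is a large constant if that scatterer misses $K_1$. We call $H_t$ \emph{physical} if $t>0$ and the closed $t$-neighborhood of $K_2$ misses the scatterers.

Up to null sets, physical holes include the holes of Types I and II of \cite{DWY}, of any size, and their finite unions. For Type II we remove a particle at the collision before it meets the hole, and \cite{DWY} at the collision after. These two leaky systems are conjugate under $f$.

\subsection{Basic definitions}

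Let $M^n$ be the set of $x$ such that the flights of $x,fx,\dots,f^nx$ are free and not in $H$. Put $M^\infty=\bigcap_nM^n$ and $\hf^n=f^n|_{M^n}$. Let $\mathcal G$ be the set of probabilities $\eta=\psi\nu$ with $\psi$ continuous on $M$ and positive on $M^\infty$. This contains the class of initial distributions of \cite{DWY}.

We say that $(f,M,H)$ \emph{has an escape law} if there are $\ra\in(0,1]$ and integers $d\ge0$, $p\ge1$ such that the following hold for every $\eta\in\mathcal G$.
\begin{itemize}
\item[(a)] $\eta(M^n)=n^d\ra^n(c_n+o(1))$, where $c_n=c_n(\eta)>0$ depends only on $n\bmod p$.
\item[(b)] Along each class $n\equiv r\bmod p$, the measures $\hf^n_*\eta/\eta(M^n)$ converge weakly to a probability $\mu_r=\mu_r(\eta)$, and $\hf_*(c_r\mu_r)=\ra\,c_{r+1}\mu_{r+1}$.
\end{itemize}
In that case $-\log\ra$ is the common escape rate. Each $\mu_r$ is conditionally invariant for $\hf^p$, and the normalization of $\sum_rc_r\mu_r$ is conditionally invariant for $\hf$.

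Let $\Si\subset M$ be the closed set of points whose flight is not free or has $G=t$. Let $\Omega$ be the set of points whose full orbit avoids $H$ and stays at positive distance from $\Si$. The surviving dynamics are \emph{mixing} if every ordered pair of periodic orbits in $\Omega$ is connected by an orbit in $\Omega$, and the periods have greatest common divisor $1$.

\subsection{Statement of results}

\begin{thm}{\bf(Typical holes of any size).}\label{t1}
There is a class of tables, called good, with the following properties.

\noindent(a) Every table has a $C^3$-neighborhood $\mathcal V$ and an integer $J_0$ such that, for each $J\ge J_0$, Lebesgue almost every table in $\mathcal V\cap\Po_J$ is good. In particular, good tables are dense.

\noindent(b) Fix a good table and a Lipschitz function $G$. For all $t$ outside a set of Hausdorff dimension zero, either $\nu(M^n)^{1/n}\to0$ or $(f,M,H_t)$ has an escape law.
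\end{thm}

Nothing is excluded if the escape is not too fast. Let $\tau_{\min}$ be the least distance between scatterers, and put $\Lambda=1+2\tau_{\min}/\max\rho$.

\begin{thm}{\bf(All tables).}\label{t2}
On any table, a physical hole with $\limsup\nu(M^n)^{1/n}>\Lambda^{-1}$ has an escape law.
\end{thm}

Since the escape rate tends to zero with the size of the hole \cite[Theorem 4]{DWY}, this covers all sufficiently small holes of Types I and II.

\begin{thm}{\bf(Common limiting distribution).}\label{t3}
Consider an escape law given by Theorem \ref{t1} or \ref{t2}. If the surviving dynamics are mixing, then $d=0$, $p=1$, and the limit does not depend on $\eta$. For Lipschitz densities and test functions the convergence is exponential.
\end{thm}

For large holes the limit can really depend on $r$ and on $\eta$; see the end of Sect.~4.4. One might still expect an escape law for \emph{every} physical hole with a finite escape rate. This is false.

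\begin{thm}{\bf(Exceptional holes).}\label{t4}
Every table in some nonempty open set has a physical hole, consisting of finitely many discs, with the following properties.

\noindent(a) $\nu(M^n)^{1/n}\to\ra>0$, but $\nu(M^n)\ge\ra^ne^{c\sqrt n}$ for some $c>0$ and infinitely many $n$.

\noindent(b) $\hf^n_*\nu/\nu(M^n)$ does not converge along any arithmetic progression.
\end{thm}

So the exceptional set in Theorem \ref{t1}(b) cannot be dropped. We do not know whether every table is good, or whether the escape rate alone exists for every physical hole. We do not study the conditional measures of $\mu_r$ on unstable manifolds.

\section{Relevant Dynamical Structures}

We embed the billiard in a uniformly hyperbolic symbolic system without singularities. Both the hole and the tangencies then appear as inequalities.

\subsection{Chains}

A flight $z$ has length $\tau$, direction angle $\omega$, and cosines $c^+=\cos(\omega-\al)$ and $c^-=-\cos(\omega-\al')$ at its two ends. Direct differentiation gives
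\begin{equation}\label{dom}
\partial\omega/\partial\al=-\rho(\al)c^+/\tau,\qquad
\partial\omega/\partial\al'=-\rho(\al')c^-/\tau .
\end{equation}
Let $z_k$ run from collision $k$ to collision $k+1$, and let $\al_k$ be the normal angle at collision $k$. The reflection law is
\[
E_k:=2\al_k-\omega(z_{k-1})-\omega(z_k)-\pi=0\pmod{2\pi}.
\]
It implies $c^-(z_{k-1})=c^+(z_k)$. This equation is smooth at tangential collisions.

Fix a table $h^0$. Choose $\ve>0$ small and then $\delta\le\ve$ small, and put
\[
\U=\{h\in C^2:\ \|h-h^0\|_{C^1}<\delta,\ -\delta<h+h''<3\max\rho^0\}.
\]
This set is convex and open in $C^2$. Its $C^3$ members with $\rho>0$ are tables. The others are used only in Lemma \ref{nondeg}, and the formulas of this subsection make sense for them too.

Let $\Phi$ be the compact set of flights of $h^0$ that meet the interior of no scatterer. Cover $\Phi$ by finitely many open squares $Q_a$ of radius at most $\ve$, with centers $z_a\in\Phi$. The indices $a$ are the \emph{letters}.

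Let $\mathcal B_a$ be the set of scatterers touched by $z_a$ between its ends. For $B\in\mathcal B_a$ and $z$ near $z_a$ put
\[
\Delta_B(z)=\mathbf n(\al_*)\cdot q(\al)-h_B(\al_*),\qquad \al_*=\omega\pm\pi/2 ,
\]
where $h_B$ is the support function of $B$ and $\mathbf n(\al_*)$ points from $B$ toward the flight. This is the signed clearance between $z$ and $B$. We take the squares so small that, on every table in $\U$, a flight $z\in Q_a$ is free exactly when $c^\pm>0$ and $\Delta_B>0$ for all $B\in\mathcal B_a$. Fix Lipschitz functions $\chi_a\ge0$, compactly supported in $Q_a$, with $\sum\chi_a\le1$. We require $\sum\chi_a=1$ on the free flights of all tables in $\U$.

Write $a\to b$ if $z_a$ ends on the scatterer where $z_b$ starts, the two normal angles differ by at most $2\ve$, and the reflection law holds up to $C_0\ve$. Here $C_0$ is chosen so that $a\to b$ whenever $Q_a,Q_b$ contain consecutive flights of a trajectory on a table in $\U$.

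A \emph{chain} $x$ consists of:
\begin{itemize}
\item a finite or infinite interval of \emph{sites} in $\mathbb Z$;
\item letters $a_k$ at these sites, with $a_k\to a_{k+1}$;
\item an \emph{end value} for the initial angle of the first flight and for the final angle of the last flight, when these exist, each within $\ve$ of the corresponding coordinate of $z_{a_k}$.
\end{itemize}
A sequence $(\al_k)$ is \emph{adapted} to $x$ if each $z_k$ is within $\sqrt\ve$ of $z_{a_k}$. Adapted sequences form a convex set.

\begin{lemma}\label{shadow}
There is $\lambda_0<1$ such that the following hold for all $h\in\U$ and all chains.

\noindent(a) Two adapted sequences with the same end values satisfy
\[
|\al_j-\tilde\al_j|\le\sum_k\lambda_0^{|j-k|}|E_k(\al)-E_k(\tilde\al)| .
\]
\noindent(b) Exactly one adapted sequence has the given end values and solves $E_k=0$ at all interior collisions. Its flights $z_k(x)$ are within $C\ve$ of $z_{a_k}$.

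\noindent(c) As functions of $h$, the $z_k(x)$ extend holomorphically and boundedly to a complex neighborhood of any compact subset of\/ $\U\cap\Po_J$. The neighborhood and the bound do not depend on $x$.
\end{lemma}

\begin{proof}
Write $\partial$ for the difference between two adapted sequences. Averaging \eqref{dom} along the segment that joins them gives
\begin{equation}\label{lin}
\partial\omega_k=-(b_k^+\partial\al_k+b_{k+1}^-\partial\al_{k+1}),\qquad
2\partial\al_k-\partial\omega_{k-1}-\partial\omega_k=\partial E_k .
\end{equation}
Since $c^\pm\ge-C\sqrt\ve$, we have $-\frac18\le b_k^\pm\le C$. The $k$th column of the resulting tridiagonal matrix has entries $b_k^-$, $2+b_k^-+b_k^+$, $b_k^+$. For $\lambda_0$ close to $1$,
\[
2+b_k^-+b_k^+-\lambda_0^{-1}(|b_k^-|+|b_k^+|)\ge1 .
\]
Hence $\sum_k\lambda_0^{|j-k|}|\partial E_k|\ge\sum_k\lambda_0^{|j-k|}|\partial\al_k|$, which proves (a). A difference of end values acts as a source term in the adjacent equation. Its effect at distance $m$ is therefore $O(\lambda_0^m)$ times its size.

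For a finite chain, the centers of the letters and the end values give an adapted sequence $\al^\circ$ with $|E_k(\al^\circ)|\le C\ve$. Solve $E(\al)=(1-s)E(\al^\circ)$ by continuation from $s=0$ to $s=1$. The Jacobian has a uniformly bounded inverse in $\ell^\infty$. By (a) the solution stays within $C\ve$ of $\al^\circ$, so it reaches $s=1$. The same bound and the implicit function theorem give (c). Infinite chains are limits of their truncations.
\end{proof}

The solution need not be a billiard orbit, since some $c^\pm$ or $\Delta_B$ may be negative.

Consider chains having $0$ as a site. Two of them lie in the same \emph{window of radius $m$} if they have the same sites and letters in $[-m,m]$, and the same end values at any end whose site lies in $(-m,m)$. Such end values are \emph{recorded} by the window. If the sites of the window are $[-m^-,m^+]$, its \emph{shape} is $(m^-,m^+)$. A window with $\max m^\pm<m$ is a single chain.

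We write $\int d\w$ for summation over letters together with integration over recorded end values. Chains converge if, for each $m$, their sites and letters in $[-m,m]$ stabilize and their recorded end values converge. The space of chains is compact, and $z_0(x)$ is continuous.

\subsection{Weights}

Fix a table in $\U$ and a hole. For a chain put $u_{k+1}=\rho(\al_{k+1})\max\{c^-(z_k),0\}$, and define
\[
g_k=\frac{u_{k+1}}{u_{k+1}+2D_k},\qquad D_k=\tau(z_k)+g_{k-1}D_{k-1},
\]
with $D=\tau$ at the first site. The recursion for $D$ is Lipschitz in $u$ and contracts $D$ by the factor $g^2$, so it also defines $D_k$ when there is no first site. We have $\tau_{\min}\le D_k\le C$ and $g_k\le\Lambda^{-1}$.

By Lemma \ref{shadow}, there is $\lambda<1$ such that $z_0$, $D_0$ and $g_0$ oscillate by $o(\lambda^m)$ on windows of radius $m$. One $\lambda$ works for all tables in $\U$.

The \emph{constraints} at site $k$ are the functions $\Delta_B(z_k)$, $B\in\mathcal B_{a_k}$, and $G(z_k)-t$. Put
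\[
W_k=\chi_{a_k}(z_k)\,g_k\,\mathbf 1\{\text{all constraints at $k$ are}>0\}.
\]
Define $\bW_k$ in the same way with $\ge0$; it is upper semicontinuous.

Let $\psi,\phi\ge0$ be Lipschitz functions on $M$, and extend them to nonnegative Lipschitz functions on $\F$. For a chain on $[0,n]$, let $W_k^*=W_k$, except that
\begin{itemize}
\item at the first site we multiply by $c_\nu u_0\psi(z_0)$, where $u_0=\rho(\al_0)\max\{c^+(z_0),0\}$;
\item at the last site we multiply by $(2+u_{n+1}/D_n)\phi(z_n)$.
\end{itemize}

\begin{lemma}\label{density}
With $\int dx$ denoting summation over letters and integration over the two end values of chains on $[0,n]$,
\[
S_n(\psi,\phi):=\int_{M^n}\psi\cdot\phi\circ f^n\,d\nu=\int\prod_{k=0}^nW_k^*(x)\,dx .
\]
\end{lemma}

\begin{proof}
Insert $\sum_a\chi_a=1$ at each flight. Fix a word. By Lemma \ref{shadow}, the surviving orbits on which its factors $\chi_{a_k}$ are positive are parametrized bijectively by those end values for which all $W_k$ and $u_0$ are positive.

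We have $d\nu=c_\nu u_0\,d\al_0\,d\omega_0$. Keep $\al_0$ fixed. Then \eqref{dom} and $d\omega_{k-1}+d\omega_k=2\,d\al_k$ give, by induction,
\[
u_{k+1}\,d\al_{k+1}=-D_k\,d\omega_k,\qquad d\omega_k=-g_k\,d\omega_{k+1}.
\]
Therefore $|d\omega_0/d\al_{n+1}|=(2+u_{n+1}/D_n)\prod_{k=0}^ng_k$.
\end{proof}

\subsection{Main Proposition}

Let $Z_0=1$ and
\[
Z_n=\sum_{a_0,\dots,a_{n-1}}\ \sup_x\prod_{k=0}^{n-1}\bW_k(x),
\]
where the supremum is over all chains with the given letters. This sequence is submultiplicative. Put $\ra=\lim Z_n^{1/n}=\inf Z_n^{1/n}$. If $\ra>0$, then for every $\xi>0$
\begin{equation}\label{Z}
\ra^n\le Z_n\le C_\xi\ra^ne^{\xi n}.
\end{equation}
Write $S_n=S_n(1,1)=\nu(M^n)$. Lemma \ref{density} gives $S_n\le CZ_{n+1}$, so escape is superexponential if $\ra=0$.

A window $\w$ of radius $m$ is \emph{undecided} if $\inf_\w|F|\le\lambda^m$ for some constraint $F$ at site $0$. For large $m$ we then have $|F|\le2\lambda^m$ on all of $\w$. On a window that is not undecided, every constraint has constant sign. Put
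\[
\|\w\|=\sup_{x\in\w}\ g_0(x)\prod_{-m^-\le k\le m^+,\ k\ne0}\bW_k(x).
\]
Over windows of one shape, $\int\|\w\|\,d\w\le CZ_{m^-}Z_{m^+}$. Our gap condition asks that the undecided windows carry exponentially less.

\medskip\noindent{\bf(R)} \emph{$\ra>0$, and there is $\gamma>0$ such that for all large $m$ and all shapes with $\max m^\pm=m$,}
\[
\int_{\rm undecided}\|\w\|\,d\w\le e^{-\gamma m}\ra^{m^-+m^+}.
\]

It suffices to check this for each constraint separately.

\begin{proposition}\label{main}
Under {\bf(R)} the system has an escape law with this $\ra$. If the surviving dynamics are mixing, the conclusions of Theorem \ref{t3} hold.
\end{proposition}

\section{Escape Dynamics by Renewal}

This section proves Proposition \ref{main}. We may assume $\gamma\le|\log\lambda|$.

\subsection{Cuts and blocks}

Let $N$ be large; it is fixed in Lemma \ref{blocks}. At any site, let $W^{[m]}$ be the infimum of $W^*$ over the window of radius $m$ about that site. Put $V_N=W^{[N]}$ and $V_m=W^{[m]}-W^{[m-1]}$ for $m>N$. Then $V_m\ge0$, and on a finite chain $W^*=\sum_{m\ge N}V_m$.

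For $m>N$, the term $V_m$ is at most the oscillation of $W^*$ on any window of smaller radius. So it vanishes unless the chain extends at least $m-1$ sites to one side. Also, for large $r<m$,
\begin{equation}\label{V}
V_m\le C\big(\lambda^r+g\cdot\mathbf 1\{\text{the window of radius $r$ is undecided}\}\big).
\end{equation}
The constant depends on $\psi,\phi$ only at the two end sites.

Expand the product in Lemma \ref{density}. Each term assigns a radius $m_k\ge N$ to every site. Call $j\in[N,n+1-N]$ a \emph{cut} if
\[
k+m_k\le j+N-1\ \text{ for all }k<j,\qquad k-m_k\ge j-N\ \text{ for all }k\ge j .
\]
Its \emph{state} is the word on $[j-N,j+N-1]$. The cuts divide the sites into \emph{blocks}.

If $j<j'$ are consecutive cuts, the weight of the block $[j,j')$ depends only on its radii and on the letters in $[j-N,j'+N-1]$. The absence of further cuts inside the block depends only on its radii. Let $R_\ell(s,s')$ be the total weight of such blocks of length $\ell$ from state $s$ to state $s'$. Define in the same way the vectors $A_\ell$ and $A'_\ell$ for first and last blocks, and the number $A''_\ell$ for terms without cuts; here we also integrate over end values. With $R(y)=\sum R_\ell y^\ell$, and similarly for the others,
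\begin{equation}\label{renew}
\sum_nS_n(\psi,\phi)\,y^{n+1}=A''(y)+A(y)^{\mathsf T}(I-R(y))^{-1}A'(y).
\end{equation}
The finite matrix $R$ does not depend on $\psi$ or $\phi$. The vector $A$ depends only on $\psi$, and $A'$ only on $\phi$.

\begin{lemma}\label{blocks}
For $N$ large, independent of $\psi$ and $\phi$, there is $\zeta<\ra$ such that $R_\ell$, $A_\ell$, $A'_\ell$ and $A''_\ell$ are all $O(\zeta^\ell)$.
\end{lemma}

\begin{proof}
Consider a block of length $\ell$. It contains no further cut, so the intervals $[k-m_k,k+m_k]$, with $k$ in the block and $m_k>N$, cover all but $CN$ of its sites.

Discard the intervals whose center is among the $N$ sites next to a bounding cut. These have $m_k\le2N$, so only $CN$ more sites are lost. From the remaining intervals select a disjoint family whose triples cover their union.

For a selected $k$ put $r_k=\lfloor m_k/2\rfloor$. The windows of radius $r_k$ about these sites are disjoint and lie in the block. Each reaches its full radius on at least one side. Moreover $\sum r_k\ge\ell/15-CN$. There are at most $1+\ell/N$ selected intervals, and $m_k\le\ell+N+1$. So, given $\xi>0$ and $N$ large, there are at most $C_Ne^{\xi\ell}$ possible selected families.

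Fix a family, and complete the letters of the block to a chain. At each unselected site, summing over the radius gives at most $\bW_k$, up to a constant at an end site. At each selected site use \eqref{V}. Now take suprema separately over the selected windows and over the gaps between them, and then sum over letters and end values.

By {\bf(R)} and \eqref{Z}, a selected window of radius $r$ and shape $(r^-,r^+)$ contributes at most
\[
C\big(\lambda^rZ_{r^-}Z_{r^+}+e^{-\gamma r}\ra^{r^-+r^+}\big)\le e^{-\gamma r/2}\ra^{r^-+r^++1}
\]
when $N$ is large. A gap of length $i$ contributes at most $C_\xi\ra^ie^{\xi i}$. For $N$ large, the product of the constants $C_\xi$ is at most $Ce^{\xi\ell}$. The total is therefore at most $C\ra^\ell e^{-\gamma\ell/30+3\xi\ell}$. Take $\xi=\gamma/180$.
\end{proof}

Let $T_\ell(s,s')$ be the coefficients of $(I-R(y))^{-1}$, and let $T_\ell$ be their sum over $s,s'$. Summing over radii gives $T_\ell\le CZ_\ell$. Draw an edge $s\to s'$ when some $R_\ell(s,s')>0$, and call a state \emph{recurrent} if it lies on a cycle.

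The next lemma shows that Lebesgue measure sees the full growth rate $\ra$.

\begin{lemma}\label{compare}
There is $\zeta_1<\ra$ such that $Z_n\le C\zeta_1^n+C\sum_{\ell\le n}\zeta_1^{n-\ell}S_\ell$.
\end{lemma}

\begin{proof}
\emph{Step 1.} For each word of length $n$ take a chain that attains the supremum in $Z_n$. Let $d_k=\min\{k,n-1-k\}$. If $d_k\ge N$, write
\[
\bW_k=\sum_{m=N}^{d_k}V_m+\big(\bW_k-W^{[d_k]}\big)
\]
and give the last term the radius $d_k+1$. That term also satisfies \eqref{V}. If $d_k<N$, keep $\bW_k$ and give it the radius $N$.

Define cuts in $[N,n-N]$ as before. The new terms have intervals that stick out of $[0,n-1]$, so they never lie between two cuts. Thus the middle blocks have exactly the weights counted by $R$. The proof of Lemma \ref{blocks} bounds the end blocks by quantities that depend only on their own letters. Hence
\[
Z_n\le C\zeta^n+C\sum_{\ell\le n}(n-\ell+1)\zeta^{n-\ell}T_\ell .
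\]
A path makes boundedly many steps before its first recurrent state and after its last one. By Lemma \ref{blocks}, it remains to show that $T_\ell(s,s')\le CS_\ell$ for recurrent $s,s'$.

\emph{Step 2.} Take a word on $[-N,\ell+N-1]$ that contributes to $T_\ell(s,s')$. Its contribution is at most $\prod_{k=0}^{\ell-1}W_k$ on \emph{every} chain with these letters.

Extend the word to a bi-infinite chain $x$ by repeating a fixed cycle at $s$ in the past and a fixed cycle at $s'$ in the future. Along these cycles finitely many compact windows occur, and $W$ has a positive infimum on each. So $\chi$, $c^\pm$ and all constraints are bounded below there by a fixed positive number.

Truncate $x$ to $[-N,\ell+N-1]$, and let the end values vary in fixed small intervals about the angles of $x$. By Lemma \ref{shadow}, the weights $W^*$ at the $2N$ outer sites remain bounded below. Lemma \ref{density} now gives $S_\ell\ge S_{\ell+2N-1}\ge cT_\ell(s,s')$.
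\end{proof}

\subsection{Asymptotics}

By Lemma \ref{blocks}, the series \eqref{renew} is meromorphic in $|y|<1/\zeta$. Since $T_\ell\le CZ_\ell$, the matrix $R(y)$ has spectral radius less than $1$ for $|y|<1/\ra$. So $R(1/\ra)$ has spectral radius at most $1$.

Suppose $|y|=1/\ra$ and $R(y)$ has eigenvalue $1$. Apply Wielandt's theorem \cite[Theorem 8.4.5]{HJ} to an irreducible diagonal block with this eigenvalue. It shows that this block is conjugate, by a unitary diagonal matrix, to the corresponding block of $R(|y|)$. Hence $(\ra y)^\ell=1$ for the total length $\ell$ of every cycle in that block.

All poles on the circle $|y|=1/\ra$ are therefore $p$th roots of unity divided by $\ra$, for one $p$. It follows that
\begin{equation}\label{poly}
\ra^{-n}S_n(\psi,\phi)=\Pi_{n\bmod p}(n)+\text{an exponentially small term},
\end{equation}
where the $\Pi_r$ are polynomials depending on $\psi,\phi$.

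For $\psi=\phi=1$ these polynomials are not all zero, by Lemma \ref{compare} and $Z_n\ge\ra^n$. Let $d$ be their largest degree. Since $S_n$ is nonincreasing, each of them has degree $d$ and positive leading coefficient. Lemma \ref{compare} then improves \eqref{Z} to
\begin{equation}\label{Zd}
Z_n\le Cn^d\ra^n\qquad(n\ge1).
\end{equation}

The measures $n^{-d}\ra^{-n}(\mathrm{id}\times f^n)_*(\nu|_{M^n})$ on $M\times M$ have bounded mass. By \eqref{poly}, their integrals against $\psi\otimes\phi$ converge along residue classes. Such products span a dense subspace of $C(M\times M)$. So the measures converge weakly, along $n\equiv r$, to nonzero measures $\mathfrak m_r$.

\begin{lemma}\label{nomass}
The first marginal of $\mathfrak m_r$ gives no mass to $\bigcup_{i\ge0}f^{-i}\Si$. The second gives no mass to $\Si\cup f^{-1}\Si$.
\end{lemma}

\begin{proof}
Fix $m$ large. By compactness, a free flight that starts close enough to $\Si$ has a cosine or a constraint of absolute value at most $\lambda^m$, for any letter with $\chi_a>0$.

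Consider the orbits in $M^n$ for which this happens at a fixed time $i<m$. A small cosine puts a factor $C\lambda^m$ into Lemma \ref{density}. A small constraint makes the window of radius $m$ at site $i$ undecided. By {\bf(R)} and \eqref{Zd}, these orbits have measure at most
\[
C\lambda^mZ_iZ_{n-i}+Ce^{-\gamma m}\ra^{i+m}Z_{n-i-m}\le C_ie^{-\gamma m}n^d\ra^n .
\]
The same estimate holds at time $n$. It also holds at time $n+1$, using Lemma \ref{density} with the hole condition omitted at the last site.

These events contain the ones given by small open neighborhoods of the closed sets $\bigcup_{j\le i}f^{-j}\Si$ at time $0$ and $\Si\cup f^{-1}\Si$ at time $n$. Let $n\to\infty$ and then $m\to\infty$.
\end{proof}

Off $\bigcup_{j\le i}f^{-j}\Si$, the indicator of $M^i$ is continuous. So the first marginal of $\mathfrak m_r$ is carried by every $M^i$, and hence by $M^\infty$. For $\eta=\psi\nu\in\mathcal G$ put
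\[
c_r=\mathfrak m_r(\psi\otimes1)>0,\qquad c_r\mu_r(\phi)=\mathfrak m_r(\psi\otimes\phi).
\]
For continuous $\phi$, the function $\mathbf 1_{M^1}\cdot\phi\circ f$ is continuous $\mu_r$-almost everywhere by Lemma \ref{nomass}. Passing to the limit in $\hf^{n+1}_*\eta=\hf_*\hf^n_*\eta$ gives $\hf_*(c_r\mu_r)=\ra c_{r+1}\mu_{r+1}$. This is the escape law.

\subsection{The mixing case}

Let $s,s'$ be recurrent. Cycles through them give periodic chains $x,x'$, with radii, whose solutions are periodic orbits in $\Omega$. Let $P\subset\Omega$ be any periodic orbit, of period $q$. Choose orbits in $\Omega$ from the orbit of $x$ to $P$, and from $P$ to the orbit of $x'$.

Code these two orbits by letters on which $\chi$ is bounded below. Use the letters of $x$ in the remote past, those of $x'$ in the remote future, and one $q$-periodic coding near $P$. Splice the two codings so that the result makes $j$ turns around $P$.

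By Lemma \ref{shadow}, for all large $j$ the spliced chain has $W_k>0$ at every site. So each site has a radius with $V>0$. Outside a finite set of sites we may use the radii of $x$ and $x'$, and then their remote cuts are still cuts. This gives paths from $s$ to $s'$ whose total lengths equal a constant plus $jq$, up to multiples of the lengths of the two cycles.

Hence the recurrent states form a single class. The greatest common divisor of its cycle lengths divides every such $q$, so it is $1$. By the Perron--Frobenius theorem, the only pole of $(I-R(y))^{-1}$ on $|y|=1/\ra$ is a simple pole at $1/\ra$, with residue of rank one. So $d=0$, $p=1$, and the limit in \eqref{poly} is a function of $\psi$ times a function of $\phi$. This completes the proof of Proposition \ref{main}.

\section{Proofs of Theorems for Billiards}

Call a table \emph{good} if, for some choice of letters, the estimate in {\bf(R)} holds for the constraints $\Delta_B$ and for every hole with $\ra>0$. We prove Theorems \ref{t1} and \ref{t2} by verifying {\bf(R)}. Theorem \ref{t3} then follows from Proposition \ref{main}.

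\subsection{Proof of Theorem \ref{t1}(b)}

We indicate dependence on $t$ by a subscript. The weights $\bW_t$ decrease as $t$ increases, and they are jointly upper semicontinuous in the chain and $t$. By compactness and $\ra=\inf Z_n^{1/n}$, we have $\ra_{t'}\downarrow\ra_t$ as $t'\uparrow t$.

Fix $\beta>0$ and a rational $t'$ with $\ra_{t'}>0$. Let $\mathcal E(t',\beta)$ be the set of $t>t'$ such that, for infinitely many $m$ and some shape with $\max m^\pm=m$,
\begin{equation}\label{bad}
\int_{\{\inf_\w|G-t|\le\lambda^m\}}\|\w\|_{t'}\,d\w>\lambda^{\beta m}\ra_{t'}^{m^-+m^+}.
\end{equation}
The integral over all windows of that shape is at most $C\lambda^{-\beta m}\ra_{t'}^{m^-+m^+}$. Two values of $t$ more than $3\lambda^m$ apart have disjoint domains of integration in \eqref{bad}. There are $2m+1$ shapes. So the $t$ satisfying \eqref{bad} at level $m$ are covered by $Cm\lambda^{-2\beta m}$ intervals of length $6\lambda^m$. Hence $\dim_H\mathcal E(t',\beta)\le2\beta$, and
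\[
\mathcal E=\bigcap_{\beta>0}\ \bigcup_{t'}\mathcal E(t',\beta)
\]
has Hausdorff dimension zero.

Let $t\notin\mathcal E$ with $\ra_t>0$. Choose $\beta$ with $t\notin\bigcup_{t'}\mathcal E(t',\beta)$. Then choose a rational $t'<t$ with $(\ra_{t'}/\ra_t)^2\le\lambda^{-\beta/2}$. Since $\|\w\|_t\le\|\w\|_{t'}$, the estimate in {\bf(R)} holds for the constraint $G-t$, with $e^{-\gamma}=\lambda^{\beta/2}$. On a good table this gives {\bf(R)}. \qed

\subsection{Proof of Theorem \ref{t1}(a)}

Write $\Delta_B(x,h)$ for the clearance of the flight $z_0(x)$ at the parameter $h$. We first show that no tangency persists under all perturbations.

\begin{lemma}\label{nondeg}
For every chain $x$ and every $B\in\mathcal B_{a_0}$ there is $h\in\U$ with $\Delta_B(x,h)\ne0$.
\end{lemma}

\begin{proof}
Consider a flight in $\Phi$ that touches $B$. Its two ends and its point of tangency are distinct points of the torus. Otherwise a part of it would close up, giving a line that meets the interior of no scatterer.

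By compactness these three points are uniformly separated. So for small $\ve$ the angles $\al_0,\al_1,\al_*$ of $z_0(x)$ at $h^0$ are distinct points of the disjoint union of circles on which $h$ is defined.

We pin the flight by making corners at its ends. Fix a smooth even function $\theta$ with $\theta=0$ near $0$, $\theta(s)=s^2/2$ for $|s|\ge1$, and $0\le\theta''\le2$. Put $\varkappa(s)=2\theta(s)/s^2$. For $i=0,1$, let $l_i(\al)=q(\al_i)\cdot\mathbf n(\al)$ be the support function of the point $q(\al_i)$. For small $w$, replace $h^0$ on $|\al-\al_i|\le w$ by
\[
h^w=l_i+\varkappa\big((\al-\al_i)/w\big)\,(h^0-l_i).
\]
Then $\|h^w-h^0\|_{C^1}=O(w)$, and the new radius of curvature is $\rho^0(\al_i)\theta''+o(1)$. So $h^w\in\U$. On an interval about $\al_i$ of length comparable to $w$, the new boundary point $q(\al)$ is constant and equal to the old $q(\al_i)$.

Insert the old solution into the equations for $h^w$. Every $E_k$ is $O(w)$. For each fixed $k$, $E_k=0$ once $w$ is small, because each of the three angles involved either equals $\al_0$ or $\al_1$ or lies outside the modified intervals. By Lemma \ref{shadow}(a), the new $\al_0,\al_1$ differ from the old ones by $o(w)$. So they lie in the interior of the intervals on which $q$ is constant.

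Fix such a $w$, and add to $h^w$ a very small bump supported near $\al_*$ and nonzero there. The angles $\al_0,\al_1$ stay in those intervals, so the segment $z_0(x)$ does not move. But $h_B(\al_*)$ changes. Hence $\Delta_B$ cannot vanish both before and after adding the bump.
\end{proof}

By continuity, $h$ in Lemma \ref{nondeg} may be taken to be a trigonometric polynomial. By compactness of the space of chains, finitely many such $h$ suffice for all $x$ and $B$. Let $J_0$ bound their degrees, and let $J\ge J_0$. Then each $\Delta_B(x,\cdot)$ is analytic and not identically zero on the connected set $\U\cap\Po_J$.

Let $K\subset\U\cap\Po_J$ be a closed ball consisting of tables. We claim that there are $C,\beta>0$ with
\begin{equation}\label{sub}
\operatorname{Leb}\{h\in K:|\Delta_B(x,h)|\le s\}\le Cs^\beta\qquad\text{for all }x,\ B,\ s>0 .
\end{equation}
At each $(x,h)$, some directional derivative of $\Delta_B$ in $h$, of some order $i\ge0$, is nonzero. By Lemma \ref{shadow}(c) and Vitali's theorem, it is bounded away from zero on a neighborhood of $(x,h)$. For $i\ge1$, a function on an interval with $|u^{(i)}|\ge c$ satisfies $\operatorname{Leb}\{|u|\le s\}\le C_i(s/c)^{1/i}$ (see \cite{CCW}). Fubini's theorem and compactness give \eqref{sub}.

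We now treat all holes at once. Let $O\subset K$ be a closed ball with rational center and radius. Let $Y\subset\F$ be a finite union of closed rational squares. Define $Z_n^{O,Y}$, $\ra^{O,Y}$ and $\|\w\|^{O,Y}$ by replacing the condition $G\ge t$ with $z\in Y$, and by taking suprema also over $h\in O$. Suppose $\ra^{O,Y}>0$.

Apply \eqref{sub} to one chain in each window. For each shape with $\max m^\pm=m$ we get
\[
\int_O\int_{\{\text{undecided for some }\Delta_B\text{ at }h\}}\|\w\|^{O,Y}\,d\w\,dh
\le C\lambda^{\beta m}Z^{O,Y}_{m^-}Z^{O,Y}_{m^+}.
\]
By \eqref{Z} and the Borel--Cantelli lemma, for almost every $h\in O$ the inner integral is at most $\lambda^{\beta m/2}(\ra^{O,Y})^{m^-+m^+}$ for all large $m$ and all shapes. There are countably many pairs $(O,Y)$. So almost every $h$ in the interior of $K$ has this property for all pairs with $h\in O$.

Fix such an $h$ and any hole with $\ra>0$. As $O$ decreases to $\{h\}$ and $Y$ decreases to $\{G\ge t\}$, upper semicontinuity gives $\ra^{O,Y}\downarrow\ra$. Choose $O,Y$ with $(\ra^{O,Y}/\ra)^2\le\lambda^{-\beta/4}$. This yields the estimate in {\bf(R)} with $e^{-\gamma}=\lambda^{\beta/4}$. So $h$ is good. \qed

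\subsection{Proof of Theorem \ref{t2}}

The hypothesis and $S_n\le CZ_{n+1}$ give $\ra\Lambda>1$. Take $\ve$ small, depending on the hole. Where a constraint is near zero, it coincides up to sign with one of finitely many functions $F$ of the following two kinds:
\begin{itemize}
\item $\al_0-\text{const}$;
\item the signed clearance from a convex set, attained at a definite distance from both ends of the flight.
\end{itemize}
Fix $F$ and a shape. Assume first that $m^+=m$. If $F$ is of the first kind and $m^-=0$, then a recorded end value is confined to an interval of length $4\lambda^m$, and {\bf(R)} is immediate. We exclude this case.

In each undecided window with $\|\w\|>0$, choose a chain that attains $\|\w\|$. Group these chains according to their \emph{past}, meaning the letters at sites $\le0$ and the initial end value if it is recorded.

\medskip\noindent\emph{Step 1: in one group, the lines of the flights $z_0$ agree up to $C\lambda^m$.}
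Apply \eqref{lin} to two chains of the group. If the initial end value is recorded, then $\partial\al=0$ there. Otherwise $m^-=m$, and we subtract the solution of \eqref{lin} that has the same value at collision $-m$ and vanishes at collision $1$. This changes $\partial\al_0$ and $\partial\omega_0$ by $O(\lambda^m)$.

Induction now gives $\partial\al_k=\kappa_k\partial\omega_k$, with $\kappa=0$ at the first site and
\[
\kappa_{k+1}=\frac{1+b_k^+\kappa_k}{b_{k+1}^-+2(1+b_k^+\kappa_k)}\in[c,1],\qquad c>0 .
\]
We know that $\partial F=O(\lambda^m)$. For the first kind, $\partial F=\partial\al_0$ and $\kappa_0\ge c$. For the second kind, $\pm\partial F=u\,\partial\al_0+D\,\partial\omega_0$. Here $u\ge-C\ve$ is an average of $\rho c^+$, and $D$, an average distance to the point of tangency, is bounded below. In both cases $\partial\omega_0$ and $\partial\al_0$ are $O(\lambda^m)$.

\medskip\noindent\emph{Step 2: counting futures.}
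Let $A$ be the number of letters and $\ell=\lfloor m/m_0\rfloor$, where $m_0$ is a large constant. The chains with $\prod_{k=0}^\ell g_k<(A\Lambda)^{-\ell}$ contribute at most $CZ_{m^-}\Lambda^{-\ell}Z_{m-\ell}$ to the integral in {\bf(R)}.

For the other chains, the product of the cosines at collisions $1,\dots,\ell+1$ is at least $C^{-\ell}$. Their flights $1,\dots,\ell$ meet the interior of no scatterer. When two nearby lines hit the same scatterer with cosines $c,c'$, reflection multiplies their distance by at most $C/(cc')$. So two of these chains from one group stay $C^\ell\lambda^m$-close, up to collision $\ell+1$, for as long as they hit the same scatterers. Fix $m_0$ so that $C^\ell\lambda^m\to0$.

By \cite[Lemma 8.4]{BSC}, at most $Cn_0$ singularity curves of $f^{n_0}$ meet at any point. Consequently, trajectories starting in a small enough ball of $M$ have at most $Cn_0^2$ different sequences of next $n_0$ nontangential collisions. Given $\xi>0$, take $n_0$ large and apply this every $n_0$ steps. For large $m$, the chains in one group have at most $Ce^{\xi\ell}$ sequences of scatterers up to collision $\ell+1$.

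Fix one such sequence. The corresponding flights agree up to $o(1)$, so the products $\prod_{k=1}^\ell\chi_{a_k}$, summed over letters, give at most $(1+o(1))^\ell$. Using $g_k\le\Lambda^{-1}$, the whole integral is at most
\[
CZ_{m^-}\Lambda^{-\ell}e^{2\xi\ell}Z_{m-\ell}\le C\ra^{m^-+m}(\ra\Lambda)^{-\ell}e^{4\xi m}.
\]
Since $m_0$ does not depend on $\xi$, a small $\xi$ gives {\bf(R)}.

If $m^-=m$, reverse time. In Step 1 we then have $\partial\al_1=\kappa\,\partial\omega_0+O(\lambda^m)$ with $\kappa\in[0,1]$. A constraint of the first kind gives $\partial\al_0=O(\lambda^m)$, and \eqref{lin} gives $(1+b_1^-\kappa)\partial\omega_0=O(\lambda^m)$. The rest is unchanged, with $g_{-1},\dots,g_{-\ell-1}$ controlling the cosines. \qed

\subsection{Proof of Theorem \ref{t4}}

We design a hole for which each visit to a certain periodic orbit must be exactly two turns shorter than the previous one. Notation in this subsection is local.

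\medskip\noindent{\bf A. The table.}
In the free region of any table, place three equal small discs at the vertices of an equilateral triangle, with convex hull disjoint from the other scatterers. Every bi-infinite word in $1,2,3$ without equal neighbors is the itinerary of exactly one orbit among these discs, and these orbits form a horseshoe \cite{M}.

Let $P$ be the orbit $(123)^\infty$. Let $\Gamma$ be the homoclinic orbit $(123)^\infty\,1213\,(123)^\infty$, and put $K=P\cup\Gamma$. Then $K$ is disjoint from its time reversal $\overline K$. The unstable eigenvalue $\mu$ of $Df^3$ at $P$ is negative, since the period is odd. Put $\ra=|\mu|^{-1/3}$.

The unstable Jacobian along a segment of $\Gamma$ of length $n$, as both of its ends tend to $P$, is asymptotic to $\beta^{-1}\ra^{-n}$ for a constant $\beta$. For small discs, the expansion at a collision is proportional to $1/\cos\varphi$ to leading order. In the limit of small discs, all collisions of $P$ and $\Gamma$ have $\cos\varphi=\sqrt3/2$, except for two on $\Gamma$ that have $\cos\varphi=1$. So $\beta\to4/3$, and we may assume $\beta>1$.

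Near a point of $P$ choose $C^1$ coordinates in which $f^3(\xi,\zeta)=(\mu\xi,\zeta/\mu)$ \cite{H}. Take points of $\Gamma$ with $f^L(\xi_0,0)=(0,\zeta_0)$. A \emph{passage} is an orbit segment of length $L$ from $(\xi,\zeta)$ near the first point to $(\xi',\zeta')$ near the second. By transversality, $X=\zeta/\zeta_0$ and $Y=\xi'/\xi_0$ are coordinates on the set of passages.

Between passages an orbit makes a \emph{run} of some number of turns near $P$. If a passage lies between long runs of $j$ and $j'$ turns, then $X\sim\mu^{-j}$ and $Y\sim\mu^{-j'}$.

The transversal displacement of a passage from $\Gamma$ at flow time $s$ is
\[
A(s)X+B(s)Y+o(|X|+|Y|).
\]
Here $A$ and $B$ are the stable and unstable Jacobi fields, with orientation carried through the reflections. They are continuous and never vanish, and along $\Gamma$ the ratio $|A/B|$ takes all positive values.

The itinerary of $\Gamma$ is invariant under time reversal combined with the mirror $2\leftrightarrow3$, about the second $1$ of $1213$. So are the periodic orbits with $j=j'$. At that collision all these orbits hit disc $1$ on the mirror axis. Hence $A+B=0$ there, and we may assume $A>0>B$ throughout.

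The horseshoe and the inequalities $\mu<0$, $\beta>1$, $AB<0$ persist under small perturbations of the table. Nothing else about the table is used below.

\medskip\noindent{\bf B. The hole.}
Choose times $s_1,s_2$ at which $r_i=A(s_i)/|B(s_i)|$ satisfy
\[
|\mu|<r_2<\mu^2<r_1<|\mu|^3 .
\]
We require the two corresponding points to lie on no scatterer and on no other flight of $K$. Take $L$ large enough that a passage includes both times. At these points put two small discs tangent to $\Gamma$, on the sides that require positive displacement at $s_1$ and negative displacement at $s_2$. Up to small relative errors, a passage avoids both discs exactly when
\begin{equation}\label{wedge}
r_2X<Y<r_1X .
\end{equation}
For a passage between long runs, this holds if and only if $j$ is even and $j'=j-2$.

Now fix a small neighborhood of $K\cup\overline K$. Any flight in $\Phi$ outside it contains a point of the open table that lies on no flight of $K$. By compactness, finitely many further discs, at positive distance from the flights of $K$ and from the scatterers, block all such flights. These discs complete the hole.

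A surviving orbit segment follows either $K$ or $\overline K$, and the two cases have equal measure. If it follows $K$, it alternates between long runs and passages that obey \eqref{wedge}.

\medskip\noindent{\bf C. The surviving mass.}
For $j\ge0$ even and $q\ge1$, let $E(j,q)$ be the set of points that begin $q$ successive passages obeying \eqref{wedge}, with $|\mu|^{-j-1}\le Y<|\mu|^{-j+1}$ at the last passage. The intermediate runs are then $j+2(q-1),\dots,j+2$, and $X\asymp|\mu|^{-j-2q}$ at the first passage.

Such an orbit stays near $P$ for $3(j+2q)+O(1)$ iterates before the first passage, and for $3j+O(1)$ iterates after the last. Its total span is $T(j,q)+O(1)$, where
\[
T(j,q)=3(q+1)(j+q)+qL .
\]
There is an even $j_+$ such that for $j\ge j_+$ these orbits miss the blocking discs, except possibly during $O(1)$ iterates at each end of the span. Moreover
\begin{equation}\label{E}
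\nu(E(j,q))\le C\beta^q\ra^{T(j,q)},\qquad
\nu(E(j,q))\ge c\beta^q\ra^{T(j,q)}\quad\text{for }j\ge j_+ .
\end{equation}
To see this, use the first $X$ and the last $Y$ as coordinates. They range over a region of area $\asymp|\mu|^{-2j-2q}$. The density of $\nu$ is comparable to the inverse unstable Jacobian from the first passage to the last. The distortion errors are exponentially small in the run lengths. These lengths are distinct, so the errors have a bounded sum.

Orbits in $M^n$ with no complete passage have measure $\asymp\ra^n$. Any other orbit that follows $K$ enters some $E(j,q)$ at its first complete passage. This can happen at no more than $(T(j,q)-n+C)_+$ different times. So
\[
c\ra^n\le S_n\le C\ra^n+C\sum_{j,q}\big(T(j,q)-n+C\big)_+\,\beta^q\ra^{T(j,q)} .
\]
Put $n_q=T(j_+,q)\asymp q^2$, and let $n\le n_q$. For a fixed number $q'$ of passages, the values $T(j,q')$ are distinct integers, so the sum over $j$ is at most $C\beta^{q'}\ra^n$. For $q'>q+C$ we have $T(j,q')-n\ge q'(q'-q-C)$, so these terms are negligible. As $\beta>1$,
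\begin{equation}\label{up}
S_n\le C\beta^q\ra^n\qquad\text{for }n\le n_q .
\end{equation}
In the other direction, $S_n\ge\nu(E(j,q))$ whenever $j\ge j_+$ and $n\le T(j,q)-C$. Together with \eqref{E} and \eqref{up}, this proves (a).

\medskip\noindent{\bf D. Failure of convergence.}
Take a continuous $\phi:M\to[0,1]$ supported near $(0,\zeta_0)$, in the set where $|\mu|^{-j_+-1}<Y<|\mu|^{-j_++1}$. Let it equal $1$ at the exit points of passages for which $Y/\mu^{-j_+}$ is close to $1$. Put $b_n=S_n(1,\phi)$.

For any fixed large $s$, a definite fraction of $E(j_+,q)$ contributes to $b_{n_q-s}$. By \eqref{E} and \eqref{up},
\[
\liminf_{q\to\infty}\ b_{n_q-s}/S_{n_q-s}>0 .
\]

Next let $n=n_q+s$, again with $s$ fixed and large. An orbit that contributes to $b_n$ comes from some $E(j_+,q')$, at a time determined by $n$ and $q'$. It must have $n\le n_{q'}+C$, so $q'>q$. Hence $b_n\le C\beta^q\ra^{n_{q+1}}$.

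On the other hand, fix $i\ge1$. Then $n_{q+1}-T(j_++2i,q+1-i)$ does not depend on $q$ and is at least $3i^2$. For large $q$, therefore,
\[
S_n\ge\nu\big(E(j_++2i,q+1-i)\big)\ge c\beta^{q-i}\ra^{n_{q+1}-3i^2}.
\]
So $\limsup_qb_n/S_n\le C\beta^i\ra^{3i^2}$ for every $i$. That is, $b_{n_q+s}/S_{n_q+s}\to0$.

Every arithmetic progression contains infinitely many $n_q-s$ for some large $s$, and infinitely many $n_q+s'$ for some large $s'$. So $b_n/S_n$ converges along no progression. This proves (b). \qed

\medskip
Finally, carry out the blocking in Part B with $K=P$ and without the two tangent discs. The survivors then circulate near $P$ or near its reversal. A density concentrated mostly near one point of these two orbits produces limits concentrated mostly near the successive images of that point. Thus the dependence of $\mu_r(\eta)$ on $r$ and on $\eta$ really occurs, and it persists when the radii of the discs are varied slightly.

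\end{document}
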